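\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\bA{{\mathbb A}}
\def\bF{{\mathbb F}}
\def\bW{{\mathbb W}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\tilde{\widetilde}
\def\phi{\varphi}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\length}{length}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Uniform degeneracy on geometric orbifold surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the locus covered by the entire curves of a smooth orbifold surface $(X/\Delta)$ of general type. If the components of $\Delta$ have non-negative self-intersection, or if $K_X+\Delta$ is ample, this locus lies in a single member of $|\lfloor N(K_X+\Delta)\rfloor|$, where $N$ is an absolute constant. No inequality between Chern numbers is assumed. In particular a minimal surface of general type contains $O(K_X^2)$ rational and elliptic curves. This order of growth is optimal, and no absolute constant works for all orbifold surfaces.
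\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A geometric orbifold in the sense of Campana \cite{C04} is a manifold $X$ together with a divisor $\Delta=\sum_i(1-\frac1{m_i})C_i$. Its entire curves are the holomorphic maps $\bC\to X$ which meet each $C_i$ only with multiplicity at least $m_i$. When $K_X+\Delta$ is big, the orbifold Green-Griffiths-Lang conjecture predicts that all of them lie in a proper subvariety $Y$.

For surfaces, Rousseau \cite[Theorem 1.1]{R10}, extending work of Bogomolov \cite{Bog} and McQuillan \cite{McQ}, obtained such a $Y$ under the hypotheses $g(C_i)\geq2$, $h^0(C_i,\cO_{C_i}(C_i))\neq0$ and
$$\overline{c_1}^2-\overline{c_2}>\sum_i\frac1{m_i}\Big(2g(C_i)-2+\sum_{j\neq i}C_i\cdot C_j\Big).$$
Further cases were treated in \cite{R12} and \cite{CDR}. Recently Guo, Hou and Xie proved the conjecture for compact and logarithmic surfaces \cite{GHX1}, and then a sharp Second Main Theorem \cite{GHX2} which gives a curve $Y$ for every orbifold surface of general type.

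Here we ask how large $Y$ is. For $c_1^2>c_2$, Miyaoka \cite{Mi} bounded the canonical degree of each rational or elliptic curve in terms of the Chern numbers. Bounds which are uniform within an algebraic family of surfaces are used in \cite{XZ} and in \cite{GHX1}, where they are derived from work of OpenAI \cite{OAI}. We know of no earlier bound for the whole of $Y$ with a constant independent of the family. Our aim is to give one.

In section 2, we fix the definitions and collect some numerical estimates.

In section 3, we reduce modulo a large prime and construct jet differentials by means of Witt vectors.

In section 4, we show that they vanish to high order along the curves that we want to count.

In section 5, we bound the locus where this can happen. The outcome is a uniform version of Vojta's inequality. We write $t_+=\max(t,0)$, and $i(C,D)$ for the number of points of the normalization of $C$ lying over $D$.

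\begin{theorem}\label{log}
For all $\Lambda\geq1$ and $\varepsilon>0$ there is a positive integer $N_0$ with the following property. Let $X$ be a smooth complex projective surface of Picard number $\rho(X)$, $D$ a reduced simple normal crossing divisor, and $H$ a big base point free divisor such that
\begin{equation}\label{hyp}
\max\{K_X\cdot H,\ D\cdot H,\ \rho(X)\}\leq\Lambda H^2.
\end{equation}
Then there is $Y\in|N_0H|$, containing $D$ and the curves of $H$-degree zero, such that every irreducible curve $C\not\subset Y$, of geometric genus $g$, satisfies
$$(K_X+D)\cdot C\leq(2g-2+i(C,D))_++\varepsilon\,H\cdot C+N_0(g-1)_+.$$
\end{theorem}

In section 6, we deduce our main result. We denote by $P$ the positive part of the Zariski decomposition of $K_X+\Delta$, and by $(\tilde C/\Delta_C)$ the normalization of a curve $C$ with its induced orbifold structure.

\begin{theorem}\label{main}
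There is an absolute constant $N$ with the following property. Let $(X/\Delta)$ be a smooth projective orbifold surface of general type, and assume one of the conditions
\begin{enumerate}
\item[(a)] $C_i^2\geq0$ for all $i$;
\item[(b)] $K_X+\Delta$ is ample, or it is nef and all the $m_i$ are finite.
\end{enumerate}
Then there is a divisor $Y\in|\lfloor N(K_X+\Delta)\rfloor|$, containing the $C_i$, such that
\begin{enumerate}
\item every non-constant orbifold morphism $f:\bC\to(X/\Delta)$ has its image in $Y$;
\item every irreducible curve $C\not\subset Y$ satisfies
$$\deg(K_{\tilde C}+\Delta_C)>0\quad\text{and}\quad P\cdot C\leq N\deg(K_{\tilde C}+\Delta_C).$$
\end{enumerate}
Without (a) and (b), the same holds with $N$ depending only on an upper bound for $\rho(X)/\vol(K_X+\Delta)$.
\end{theorem}

Condition (a) follows from $h^0(C_i,\cO_{C_i}(C_i))\neq0$. So the orbifolds of \cite{R10} are all covered by the absolute constant, and the hypotheses on the genera and on the Chern classes are not needed. The case $\Delta=0$ gives

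\begin{corollary}\label{cor}
On a minimal surface $X$ of general type there are at most $(N+39)K_X^2$ curves of geometric genus $0$ or $1$, and the sum of their canonical degrees is at most $NK_X^2$.
\end{corollary}

We end with examples which show that these bounds are optimal up to the value of $N$, and that $N$ cannot be absolute for arbitrary orbifold surfaces. We make no attempt to optimize $N$, and we obtain nothing in dimension three or more.

The exclusion of Zariski dense entire curves in (1) is not ours. It is quoted from \cite{GHX2}, and under the hypotheses of \cite{R10} it can be quoted from there instead. Theorem \ref{log}, assertion (2) and corollary \ref{cor} do not depend on any recent preprint.

Witt jets go back to Greenberg \cite{Gr}, and were applied to diophantine bounds by Buium \cite{Bu}. The idea of using them to control curves of small genus, through the concentration of the row degrees of a monomial, is due to OpenAI \cite{OAI}. We know that work only from the accounts in \cite[\S1]{GHX1} and \cite[\S1.4]{GHX2}, so our arguments may overlap with it further. The concentration argument has its source in Demailly's paper \cite{De}, and it is used in \cite{GHX2} to reach truncation level one. Our count of conditions along $D$ follows the pattern of \cite{R10}, and our zero estimate is modelled on Faltings' product theorem \cite{Fa}.

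\section{Geometric orbifolds and polarized surfaces}

\subsection{Geometric orbifolds}
A smooth projective orbifold surface $(X/\Delta)$ consists of a smooth complex projective surface $X$ and $\Delta=\sum_i(1-\frac1{m_i})C_i$, where $m_i\in\{2,3,\dots,\infty\}$ and $D=\sum_iC_i$ has simple normal crossings. It is of general type if $K_X+\Delta$ is big. A holomorphic map $f:\bC\to X$ with $f(\bC)\not\subset D$ is an orbifold morphism if every point of $f^*C_i$ has multiplicity at least $m_i$. No divisibility is required.

Let $C\not\subset D$ be an irreducible curve, with normalization $\tilde C$ of genus $g$. For $y\in\tilde C$ over $D$, let $e_{i,y}$ be the order of $C_i$ at $y$, and put
$$m_y=\max_{i:\,e_{i,y}>0}\Big\lceil\frac{m_i}{e_{i,y}}\Big\rceil,\qquad\Delta_C=\sum_y\Big(1-\frac1{m_y}\Big)y.$$
A non-constant orbifold morphism $\bC\to(X/\Delta)$ with image in $C$ lifts to an orbifold morphism $\bC\to(\tilde C/\Delta_C)$. Since $1/m_y\leq\sum_ie_{i,y}/m_i$, we have
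\begin{equation}\label{orb}
2g-2+i(C,D)\leq\deg(K_{\tilde C}+\Delta_C)+(D-\Delta)\cdot C.
\end{equation}

We use two results from value distribution theory.

\begin{theorem}[Nevanlinna, see \cite{CW}]\label{nev}
If a compact orbifold curve $(C/\Delta')$ receives a non-constant orbifold morphism from $\bC$, then $\deg(K_C+\Delta')\leq0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{GHX2}}]\label{smt}
Let $X$ be a smooth projective surface, $D$ a reduced simple normal crossing divisor, $A$ an ample line bundle and $f:\bC\to X$ a Zariski dense entire curve. Outside a set of radii of finite measure,
$$T_f(r,K_X+D)\leq N^1_f(r,D)+o(T_f(r,A)).$$
\end{theorem}

\subsection{Numerical estimates}
From here to the end of section 5, $(X,D,H)$ is as in theorem \ref{log}, $D=\sum_iC_i$ and $d=H^2$. The constants in $O(\cdot)$ depend only on $\Lambda$.

Three general sections of $H$ define a generically finite morphism $\pi:X\to\bP^2$. The pull-back $\Gamma$ of the line at infinity is smooth, irreducible and transverse to $D$. Let $x_1,x_2$ be the affine coordinates of $\pi$ and $R$ its ramification divisor, which contains the curves of $H$-degree zero. We represent $H$ by $\Gamma$ and $K_X$ by $R-3\Gamma$.

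\begin{lemma}\label{num}
The following are $O(d)$: the number $K_X\cdot H$, the logarithmic Chern numbers $\overline{c_1}^2$ and $\overline{c_2}$, the numbers of components and of nodes of $D$, and the sums $\sum_i|C_i^2|$ and $\sum_i|(K_X+D)\cdot C_i|$. Moreover there is an integer $a_1=a_1(\Lambda)$ such that $h^0(aH)\geq a^2d/4$ for $a\geq a_1$, and such that some divisor $G\in|a_1H|$ satisfies $G\geq\Gamma+R+D$.
\end{lemma}

\begin{proof}
As $R\geq0$, we have $K_X\cdot H\geq-3d$. The vanishing of $H^1(X,-H)$ gives $h^1(\cO_X)\leq g(\Gamma)=O(d)$. Also $h^0(K_X)\leq\sum_{b\geq0}h^0(\Gamma,K_X-bH)=O(d)$. So $\chi(\cO_X)=O(d)$. Passing to a minimal model and using the Hodge index theorem, we get
$$\min(0,8\chi(\cO_X))-\rho(X)\leq K_X^2\leq(K_X\cdot H)^2/d.$$
Hence $K_X^2$ and $c_2(X)$ are $O(d)$.

The irreducible curves orthogonal to $H$ are numerically independent, so $D$ has at most $D\cdot H+\rho(X)$ components. The form $\|\alpha\|^2=2(\alpha\cdot H)^2/d-\alpha^2$ is positive definite, $|\alpha\cdot\beta|\leq\|\alpha\|\|\beta\|$, and $\|K_X\|^2=O(d)$. Since $(K_X+D)\cdot C_i\geq-2$, we have $\|D\|^2\leq O(d)+\|K_X\|\|D\|$, so $\|D\|^2=O(d)$. This bounds $D^2$, $\overline{c_1}^2$ and $\sum_i|(K_X+D)\cdot C_i|$. If $\nu$ is the number of nodes, the remaining bounds follow from
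$$(K_X+D)\cdot D=\sum_i(2g(C_i)-2)+2\nu,\qquad\overline{c_2}=c_2(X)+(K_X+D)\cdot D-\nu,$$
from $\sum_iC_i^2=D^2-2\nu$, and from $C_i^2\leq(H\cdot C_i)^2/d$.

Finally, for $a$ large in terms of $\Lambda$, the divisors $aH$ and $aH-\Gamma-R-D$ have $h^2=0$ and Euler characteristic $a^2d/2+O(ad)$.
\end{proof}

We fix such a divisor $G$ and put $X^\circ=X\setminus G$.

\section{Witt jet differentials}

\subsection{Reduction modulo $p$}\label{red}
Suppose we are also given finitely many non-constant maps $f:C\to X$ from smooth projective curves, with distinct images not contained in $G$. All our data are defined over a finitely generated subring of $\bC$. After inverting an element, we may assume that this ring is smooth over $\mathbb Z$, that any given finite set of primes is invertible in it, and that the properties stated so far hold in every geometric fibre. We also arrange that the images of the maps $f$ stay integral and distinct, and that the points of each $f^{-1}(D)$ extend to disjoint sections along which the contact orders are constant.

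Choose a homomorphism from this ring to $\bF=\overline{\bF}_p$. By smoothness it lifts to the ring of Witt vectors $W=W(\bF)$. We obtain a smooth projective $W$-scheme $\cX$ carrying lifts of $\pi$, of the divisors $C_i,\Gamma,R,G$, and of the maps $f$. \emph{Until the proof of theorem \ref{log}, the letters $X,D,\dots$ refer to the special fibre.} Intersection numbers and Chern numbers are unchanged.

\subsection{Witt jets}
Fix $k\geq1$. For an $\bF$-algebra $A$, let $\bW(A)$ be the ring of Witt vectors $a=(a_0,\dots,a_k)$. We write $[b]=(b,0,\dots,0)$, and $V$ for the shift. The $j$-th component of $a+b$ is a polynomial in the $a_l,b_l$ with $l\leq j$, homogeneous of degree $p^j$ when $a_l$ and $b_l$ are given degree $p^l$. Moreover
\begin{equation}\label{witt}
a=\sum_jV^j[a_j],\qquad V^j[b]\cdot V^l[c]=V^{j+l}[b^{p^l}c^{p^j}].
\end{equation}
These rules give at once

\begin{lemma}\label{fil}
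Let $\bF\subset A_0\subset A_1\subset\cdots$ be subspaces of $A$ with $A_vA_w\subset A_{v+w}$. The vectors with $a_j\in A_{jp^j}$ for all $j$ form a $W$-subalgebra of $\bW(A)$. It maps onto $A_0$, and the kernel $\mathfrak n$ satisfies $\mathfrak n^{k+1}=0$. In particular, if $p\nmid e$, every element of $1+\mathfrak n$ has a unique $e$-th root in $1+\mathfrak n$.
\end{lemma}

Let $\mathcal U$ be a smooth affine $W$-scheme with \'etale coordinates $z_i$ and special fibre $U$. A point of $\mathcal U(\bW(A))$ is the same as a point of $U(A)$ together with lifts $(z_{i0},\dots,z_{ik})$ of its coordinates. Hence the functor $A\mapsto\cX(\bW(A))$ is represented by a variety $J\to X$ which is locally $U\times\bA^{2k}$. A function $\phi$ on $\mathcal U$ has components $\phi_0,\dots,\phi_k$, which are polynomials over $\cO(U)$ in the $z_{ij}$, $j\geq1$. We say that $z_{ij}$ has \emph{level} $j$ and \emph{weight} $jp^j$.

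\begin{lemma}\label{change}
For $j\geq1$, the polynomial $\phi_j$ has weight at most $jp^j$, and
$$\phi_j=\sum_i\Big(\frac{\partial\phi}{\partial z_i}\Big)^{p^j}z_{ij}+(\text{a polynomial in variables of level}<j).$$
\end{lemma}

\begin{proof}
Filter $\cO(U)[z_{ij}]$ by weight. The coordinates of the universal point lie in the subalgebra of lemma \ref{fil}, so by \'etaleness the point itself is defined over this subalgebra. This is the first assertion. Modulo the image of $V^{j+1}$, the image of $V^j$ is an ideal of square zero. The second assertion follows from Taylor's formula and (\ref{witt}).
\end{proof}

By a \emph{chart} we mean \'etale coordinates $z_1,z_2$ on an open subset of $\cX$ such that $z_1z_2$ is an equation of the lift of $D$, each $z_i$ being a unit or an equation of one component. Put $\zeta_i=z_i/[z_{i0}]$. Its components are $\zeta_{i0}=1$ and $\zeta_{ij}=z_{ij}/z_{i0}^{p^j}$.

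\begin{definition}
$E_M$ is the locally free sheaf on $X$ generated in each chart by the monomials $\zeta^\mu=\prod_{i}\prod_{j\geq1}\zeta_{ij}^{\mu_{ij}}$ of weight $\sum jp^j\mu_{ij}\leq M$. The row degrees of $\mu$ are $\ell_i(\mu)=\sum_jp^j\mu_{ij}$, for $i=1,2$.
\end{definition}

Locally, a coordinate of a second chart is a unit, or a unit times some $z_i$. So lemmas \ref{fil} and \ref{change} show that $E_M$ is well defined. They also show that, modulo variables of lower level, the $\zeta_{ij}$ transform like the forms $dz_i/z_i$ pulled back by the $j$-th power of the Frobenius $F$. Put $l_j=\mu_{1j}+\mu_{2j}$. The lexicographic order on $(l_k,\dots,l_1)$ therefore gives a filtration of $E_M$ with graded pieces
\begin{equation}\label{gr}
\bigotimes_{j=1}^kS^{l_j}F^{j*}\Omega_X(\log D),\qquad\sum_jjp^jl_j\leq M.
\end{equation}

From now on $n$ is a large and sufficiently divisible integer, and
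$$h=1+\frac12+\dots+\frac1k,\qquad M=(2k+1)n,\qquad\ell=hn.$$

\begin{lemma}\label{conc}
Average over the monomials of weight at most $M$, and let $n\to\infty$. The mean of $(\ell_i-\ell)/n$ tends to $0$. The mean of its fourth power has a limit which is bounded independently of $k$ and $p$.
\end{lemma}

\begin{proof}
The points $t=(jp^j\mu_{ij}/M)$ equidistribute in the simplex $\{t_{ij}\geq0,\ \sum t_{ij}\leq1\}$, and $\ell_i/n=(2k+1)\sum_jt_{ij}/j$. Take $2k+1$ independent exponential variables $\theta_0,\theta_{ij}$ of mean $1$, with sum $\sigma$. Then $t=(\theta_{ij}/\sigma)$ is uniform on the simplex and independent of $\sigma$. So $(2k+1)\sum_jt_{ij}/j-h$ is the conditional expectation of $\Theta=\sum_j(\theta_{ij}-1)/j$ given $t$. The variable $\Theta$ has mean zero, and
$$\mathbb E\,e^{\pm\Theta/2}=\prod_j\frac{e^{\mp1/(2j)}}{1\mp1/(2j)}\leq\exp\sum_j\frac1{4j^2}.$$
We conclude by Jensen's inequality.
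\end{proof}

\subsection{Contact conditions}
Along a curve, a section of $E_M$ may acquire a pole of order $M$ at each point over $D$. We now bring this order down to about $\ell$.

Let $e=(e_1,e_2)$ with $e_1\geq1$, $e_2\geq0$ and $|e|=e_1+e_2<p$. In a chart, put
$$\omega_1=\zeta_1^{1/e_1},\qquad\omega_2=\zeta_2\,\omega_1^{-e_2},\qquad\lambda_e=\ell+n|e|.$$
By lemma \ref{fil}, the monomials $\omega^\mu$ of weight at most $M$ in the components $\omega_{ij}$ form another basis of $E_M$. For each $e$ we expand a local section as $Q=\sum_\mu c_\mu\omega^\mu$. We fix one chart at each node of $D$.

\begin{definition}\label{adm}
$Q$ is admissible if the following conditions hold for all $\mu$.
\begin{enumerate}
\item If $e_2=0$ and $z_1$ defines $C_i$, then $e_1\ord_{C_i}(c_\mu)\geq\ell_1(\mu)-\lambda_e$.
\item If $e_2\geq1$, then at each node, in the chosen chart, $c_\mu$ vanishes to order at least $\ell_1(\mu)-\lambda_e$.
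\end{enumerate}
\end{definition}

The same definition applies to twists of $E_M$, using local trivializations.

Let us check that (1) is independent of the chart. It reads $\nu(Q)\geq-\lambda_e$, where $\nu$ is the valuation $\nu(Q)=\min_\mu(e_1\ord_{C_i}(c_\mu)-\ell_1(\mu))$. Extend $\nu$ after adjoining a root $u_0=z_{10}^{1/e_1}$, and let $\cO_\nu$ be the valuation ring. The vectors $[u_0]\omega_1$, $z_1=([u_0]\omega_1)^{e_1}$ and $z_2$ lie in $\bW(\cO_\nu)$. Hence a function on $\cX$ which is a unit at the generic point of $C_i$ gives a unit of $\bW(\cO_\nu)$. In a second chart, $z_1'/z_1$ and $z_2'$ are such functions, so $[u_0]\omega_1'$ and $\omega_2'$ lie in $\bW(\cO_\nu)$. This gives $\nu\geq\nu'$, and $\nu=\nu'$ by symmetry.

\begin{proposition}\label{exist}
There is a positive integer $a_2=a_2(\Lambda)$, independent of $k$ and $p$, such that for
$$B=a_2nH-\ell(K_X+D)$$
and $n$ large enough, $E_M(B)$ has a non-zero admissible global section.
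\end{proposition}

\begin{proof}
Put $y=y(\mu)=1+(|\ell_1-\ell|+|\ell_2-\ell|)/n$ and $\Pi=dn^2\rk E_M$. By lemma \ref{conc}, the mean of $y^4$ is bounded by an absolute constant. We use lemma \ref{num} throughout.

Let $\alpha_1,\alpha_2$ be the Chern roots of $\Omega_X(\log D)$. By (\ref{gr}), those of $E_M(B)$ are
$$(\ell_1-\ell)\alpha_1+(\ell_2-\ell)\alpha_2+a_2nH.$$
The set of monomials is symmetric in the two rows, so Riemann-Roch and lemma \ref{conc} give, for $n$ large,
$$\chi(E_M(B))=\big(a_2^2/2+O(1)\big)\Pi.$$

By Serre duality,
$$h^2(E_M(B))\leq\sum_{b\geq0}h^0\big(\Gamma,E_M^\vee(K_X-B-bH)|_\Gamma\big).$$
On $\Gamma$, the bundle $\Omega_X(\log D)$ is an extension of $K_X+D+H$ by $-H$. So the $b$-th bundle in this sum is filtered by line bundles, indexed by $\mu$, of degree at most $O(dny)-bd$. A line bundle of degree $t$ on a smooth curve has at most $(t+1)_+$ independent sections. Hence $h^2(E_M(B))\leq\sum_\mu O(dn^2y^2)=O(\Pi)$.

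For fixed $i$ and $e=(e_1,0)$, condition (1) defines a subsheaf of $E_M(B)$. Let $\mathcal T_{i,e}$ be the quotient. We filter it first by the filtration (\ref{gr}), then by the powers of the ideal of $C_i$, and then by means of the residue sequence
$$0\to\cO_{C_i}(K_X+D)\to\Omega_X(\log D)|_{C_i}\to\cO_{C_i}\to0.$$
Since $\zeta_{1j}=e_1\omega_{1j}$ modulo variables of lower level, the local generators $z_{10}^b\omega^\mu$ are adapted both to these filtrations and to the subsheaf. So the graded pieces of $\mathcal T_{i,e}$ are the line bundles
$$\cO_{C_i}\big((\ell_2(\mu)-\ell)(K_X+D)-bC_i+a_2nH\big),\qquad0\leq e_1b<\ell_1(\mu)-\lambda_e.$$
For a given $\mu$ this forces $e_1<y$ and $b<ny$. For a given $(\mu,e_1,b)$, the sum over $i$ of the $h^0$ of these bundles is $O(dn(y+a_2))$. Therefore
$$\sum_{i,e}h^0(\mathcal T_{i,e})\leq\sum_\mu O\big(dn^2y^2(y+a_2)\big)=O(a_2\Pi).$$

At a node, and for a given $\mu$, condition (2) is empty unless $|e|<y$. It then amounts to at most $(ny)^2$ linear equations. All the nodes together impose $\sum_\mu O(dn^2y^4)=O(\Pi)$ equations.

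The admissible sections thus form a space of dimension at least $(a_2^2/2-O(a_2))\Pi$. This is positive for a suitable $a_2$.
\end{proof}

We fix such a section $Q$.

\section{A vanishing theorem}

\subsection{Derivatives}
Put $r=2k+2=\dim J$. The functions $x_1,x_2$ are \'etale coordinates over $X^\circ$. So the part of $J$ over $X^\circ$ is $J^\circ=X^\circ\times\bA^{2k}$, and it is \'etale over the additive group $\bW^2$. Translations of this group lift formally to $J^\circ$. For a function $\phi$ on $J^\circ$ we write
$$\phi(x+\eta)=\sum_I(\partial_I\phi)(x)\,\eta^I,\qquad\|I\|=\sum_{i,j}p^jI_{ij},$$
where $x+\eta$ is the Witt sum, $i=1,2$ and $0\leq j\leq k$. These operators obey the Leibniz rule. Since Witt addition is associative and homogeneous,
\begin{equation}\label{comp}
\partial_I\partial_{I'}\ \text{is a linear combination of the }\partial_{I''}\text{ with }\|I''\|=\|I\|+\|I'\|.
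\end{equation}

As $B$ is supported on $G$, we regard $Q$ as a function on $J^\circ$. By lemma \ref{change} it has weight at most $M$ in the $x_{ij}$, $j\geq1$. By homogeneity, so has each $\partial_IQ$. To control the poles along $G$ we need a form of Newton's lemma.

Let $\cO\supset\bF$ be a complete discrete valuation ring. Let $\xi\in\cX(\bW(\cO))$ be a point whose reduction $\xi_0\in X(\cO)$ is not contained in $G$. Let $s=(s_0,\dots,s_k)$ be the value at $\xi$ of a local equation of the lift of $G$. For a finite set of variables $T$ and an integer $b\geq0$, put
$$\mathcal A_b=\{a\in\bW(\cO[[T]][1/s_0]):\ s_0^{bjp^j}a_j\in\cO[[T]]\text{ for all }j\}.$$
By lemma \ref{fil} this is a nilpotent extension of $\cO[[T]]$, hence a henselian local ring. Let $\mathfrak i$ be the kernel of the map $\mathcal A_b\to\cO$, $a\mapsto a_0|_{T=0}$.

\begin{lemma}\label{newton}
If $\eta_1,\eta_2\in[s_0]^r\mathfrak i$, there is $\xi'\in\cX(\mathcal A_b)$ with $x(\xi')=x(\xi)+\eta$ and $\xi'\equiv\xi$ modulo $s\mathfrak i$. In particular, a local equation of the lift of $C_i$, $\Gamma$ or $R$ takes the same value at $\xi$ and $\xi'$ up to a unit.
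\end{lemma}

\begin{proof}
From $([s_0]-s)^{k+1}=0$ we see that $s$ divides $[s_0]^{k+1}$. So $\eta_i\in s^2\mathfrak i$. Locally $\cX$ is defined, over an affine chart of $\bP^2$ with coordinates $y$, by equations $\Phi(y,w)=0$, as many as there are unknowns $w$. The determinant of $\partial\Phi/\partial w$ is an equation of the ramification divisor.

Write $\xi=(y,w)$. Translation by $\eta$ is an automorphism of $\bP^2$ congruent to the identity modulo $s^2\mathfrak i$. It sends $y$ to a point $y'$ with $\Phi(y',w)=s^2\iota$, where $\iota$ has entries in $\mathfrak i$. The determinant of $\Theta=(\partial\Phi/\partial w)(y',w)$ divides $s$, so $\Theta\Theta'=s\cdot\mathrm{Id}$ for some matrix $\Theta'$. Then
$$\Phi(y',w+su)=s\,\Theta\big(u+\Theta'(\iota+\Psi(u))\big),$$
where $\Psi$ has order at least two. By Hensel's lemma, $u+\Theta'(\iota+\Psi(u))$ has a zero with entries in the maximal ideal. By Nakayama's lemma these entries lie in $\mathfrak i$.
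\end{proof}

At $T=0$ the reduction of $\xi'$ is $\xi_0$. So $Q(\xi')$ is given by the Taylor expansion above.

\begin{lemma}\label{degree}
There is an integer $a_3=a_3(k,\Lambda)$ such that, for $\|I\|\leq n/r$, the polynomial $\partial_IQ$ has degree at most $a_3n/p^j$ in $x_{ij}$ for $j\geq1$, and has its coefficients in $H^0(X,\cO_X(a_3nG))$.
\end{lemma}

\begin{proof}
The first assertion follows from the bound on the weight. For the second, let $\cO$ be the completed local ring of $X$ along a component of $G$, and let $\xi$ be any lift of the tautological point. We take variables $T_{ij}$ and $T'_{ij}$, and put $\hat x_i=(x_{i0},T'_{i1},\dots,T'_{ik})$.

Since $s\,x_i(\xi)$ is integral, $\hat x_i-x_i(\xi)$ lies in $[s_0]^{-k-1}\bW(\cO[[T,T']])$. Its initial component is zero. So for $b=3k+3$ it lies in $[s_0]^r\mathfrak i$, and lemma \ref{newton} applies to
$$\eta_i=\hat x_i-x_i(\xi)+[s_0]^r(T_{i0},\dots,T_{ik}).$$
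We obtain
$$Q(\xi')=\sum_I(\partial_IQ)(\hat x)\,s_0^{r\|I\|}T^I.$$
In a chart, $z_i(\xi')\in\mathcal A_b$ and $z_{i0}(\xi')$ divides $s_0$. Hence $s_0^{(b+1)jp^j}\zeta_{ij}(\xi')$ is integral. Since $Q$ is a section of $E_M(B)$, the poles of the coefficients of $\partial_IQ$ are bounded by $B+((b+1)M+r\|I\|)G$. It remains to note that $B\leq(a_2n+3\ell)G$.
\end{proof}

\subsection{Vanishing along curves}
Let $f:C\to X$ be one of the maps of \ref{red}. Let $g$ be the genus of $C$ and $i(f)$ the cardinality of $f^{-1}(D)$. We assume $p>g$ and $p>\deg f^*D$.

\begin{theorem}\label{vanish}
Suppose that
\begin{equation}\label{bad}
\deg f^*(K_X+D)>i(f)+\frac{a_2+2a_1}{h}\deg f^*H+(4k+2)g.
\end{equation}
Then $f$ has a rational lift $\tilde f:C\dashrightarrow J$ such that $(\partial_IQ)\circ\tilde f=0$ whenever $\|I\|\leq n/r$.
\end{theorem}

\begin{proof}
Let $\mathcal C$ be the given lift of $C$ to $W$. Choose an effective divisor $S$ of degree $2g$ on $C$, disjoint from $f^{-1}(G)$. We claim that the Witt jet space of $\mathcal C$ has a rational section such that, for every local coordinate $t$, the component $t_j$ has poles bounded by $jp^jS$. By lemma \ref{change} this condition does not depend on $t$, and the local extensions from level $j-1$ to level $j$ form a torsor under $T_C^{\otimes p^j}(jp^jS)$. This line bundle has degree at least $2p>2g-2$, so its $H^1$ vanishes. This proves the claim. Composing the section with $\mathcal C\to\cX$ gives $\tilde f$.

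Let $\phi=(\partial_IQ)\circ\tilde f$. Near $S$, its poles are bounded by $MS$, because $\partial_IQ$ has weight at most $M$.

Let $y\notin S$, and let $\cO$ be the completed local ring of $C$ at $y$. Then $\tilde f$ gives a point $\xi\in\cX(\bW(\cO))$. Lemma \ref{newton}, with $b=0$ and $\eta_i=[s_0]^r(T_{i0},\dots,T_{ik})$, gives $\xi'\in\cX(\bW(\cO[[T]]))$. The coefficient of $T^I$ in $Q(\xi')$ is $s_0^{r\|I\|}\phi$.

If $f(y)\notin D$, the $\zeta_{ij}(\xi')$ are integral. Therefore
\begin{equation}\label{ord}
\ord_y\phi\geq-\ord_yf^*B-r\|I\|\ord_yf^*G.
\end{equation}

If $f(y)\in D$, let $e=(e_1,e_2)$ be the contact orders in a chart as in definition \ref{adm}. Let $u\in\bW(\cO)$ be the value of a local equation of the section of $\mathcal C$ marked by $y$. Then $u_0$ is a uniformizer, and $z_i(\xi')=u^{e_i}w_i$ with units $w_i$. Put $\overline w_i=w_i/[w_{i0}]$. We have
$$[u_0]\,\omega_1(\xi')=u\,\overline w_1^{\,1/e_1},\qquad\omega_2(\xi')=\overline w_2\,\overline w_1^{\,-e_2/e_1},$$
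and both vectors are integral. So $u_0^{\ell_1(\mu)}\omega^\mu(\xi')$ is integral. As $Q$ is admissible, $u_0^{\lambda_e}c_\mu\omega^\mu$ is integral at $\xi'$ for every $\mu$. Thus (\ref{ord}) holds at $y$ after subtracting $\lambda_e=\ell+n\ord_yf^*D$ from its right hand side.

If $\phi\neq0$, its orders add up to zero. This gives
$$\ell\big(\deg f^*(K_X+D)-i(f)\big)\leq n\deg f^*(a_2H+D+G)+2gM.$$
Since $\deg f^*D\leq\deg f^*G=a_1\deg f^*H$ and $h\geq1$, this contradicts (\ref{bad}).
\end{proof}

\section{A zero estimate}

Let $\mathfrak a_t$ be the ideal of $\cO_{J^\circ}$ generated by the $\partial_IQ$ with $\|I\|\leq t$, and let $V_t\subsetneq J^\circ$ be its zero set. By (\ref{comp}) and the Leibniz rule, $\partial_I\mathfrak a_t\subset\mathfrak a_{t+\|I\|}$. Put
$$N_1=r!\,(a_1a_3r^3)^r.$$

\begin{theorem}\label{zero}
Assume $p>N_1$. The irreducible curves of $X$ which are dominated by a subvariety of $V_{n/r}$ have total $H$-degree at most $r2^rN_1d$.
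\end{theorem}

We begin with the property of Witt vectors which has no analogue for ordinary jets. Let $\partial_{ij}$ be the operator given by the coefficient of $\eta_{ij}$. The $\partial_{ij}$ form a basis of the invariant vector fields, and
\begin{equation}\label{power}
\partial_{ij}^{\,p}=\partial_{i,j+1}\qquad(j<k).
\end{equation}
Indeed, $\partial_{ij}^{\,p}$ is an invariant vector field on the $i$-th factor of $\bW^2$, homogeneous of degree $-p^{j+1}$. So it is a multiple of $\partial_{i,j+1}$. From $\partial_{ij}x_{ij}=1$ and $\partial_{ij}x_{i,j+1}=-x_{ij}^{p-1}$, the factor is $-(p-1)!=1$.

Let $Z\subsetneq J^\circ$ be irreducible of codimension $c$. We attach to it two sets of $c$ indices $(i,j)$. Going through the levels in increasing order, we extract from the $\partial_{ij}$ a basis of the normal space of $Z$ at its generic point, and we call $\Sigma$ the set of indices used. In the same order we extract from the $x_{ij}$ a transcendence basis of $\bF(Z)$, and we call $\Sigma'$ the set of indices \emph{not} used. For a set of indices, $w$ denotes the sum of the levels.

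\begin{lemma}\label{levels}
We have $w(\Sigma)\leq w(\Sigma')$, with strict inequality if $Z$ dominates $X$.
\end{lemma}

\begin{proof}
Let $\sigma_j$ and $\sigma'_j$ be the numbers of indices of level at most $j$ in $\Sigma$ and in $\Sigma'$. Then $w(\Sigma')-w(\Sigma)=\sum_{j<k}(\sigma_j-\sigma'_j)$.

The closure of the image of $Z$ in the jet space of level $j$ has codimension $\sigma'_j$ and is generically smooth. The $\partial_{il}$ with $l\leq j$ project to a frame of this jet space. So their span in the normal space of $Z$ maps onto the normal space of the image, and $\sigma_j\geq\sigma'_j$.

If $Z$ dominates $X$, then $\sigma'_0=0$. If we had $\sigma_0=0$, the fields $\partial_{10}$ and $\partial_{20}$ would preserve the ideal of $Z$. By (\ref{power}) so would all the $\partial_{ij}$, which is impossible as $Z\neq J^\circ$.
\end{proof}

\begin{proof}[Proof of theorem \ref{zero}]
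Put $\tau=n/r^2$. Let $C$ be a curve dominated by an irreducible subvariety of $V_{n/r}=V_{r\tau}$. Choose a chain $Z_r\subset\dots\subset Z_0$ containing this subvariety, with $Z_b$ an irreducible component of $V_{b\tau}$. For reasons of dimension two consecutive terms coincide. So there are $b<r$ and a component $Z$ of $V_{b\tau}$, contained in $V_{(b+1)\tau}$, whose image is dense in $C$ or in $X$. Put $\delta(Z)=H\cdot C$ in the first case and $\delta(Z)=d$ in the second.

Let $c,\Sigma,\Sigma'$ be attached to $Z$ as above. Setting $\eta_{ij}=0$ for $(i,j)\notin\Sigma$ in the Taylor expansion gives a local homomorphism
$$\cO_{J^\circ,Z}\longrightarrow\bF(Z)[[\eta_{ij}:(i,j)\in\Sigma]].$$
It is bijective on residue fields and on cotangent spaces, hence surjective modulo any power of the maximal ideal. It sends $\mathfrak a_{b\tau}$ into the ideal generated by the $\eta^I$ with $\|I\|>\tau$. Counting the monomials with $I_{ij}\leq\tau/(rp^j)$, we get
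\begin{equation}\label{length}
\length(\cO_{J^\circ,Z}/\mathfrak a_{b\tau})\geq(n/r^3)^c\,p^{-w(\Sigma)}.
\end{equation}

Now fix $b$ and $\Sigma'$, and consider all the $Z$ with these data. Compactify $J^\circ$ to $X\times(\bP^1)^{2k}$. For $j\geq1$ let $H_{ij}$ be the divisor $x_{ij}=\infty$, and put $H_{10}=H_{20}=H$. By lemma \ref{degree}, the generators of $\mathfrak a_{b\tau}$ are global sections of the nef divisor
$$\mathcal L=a_3n\Big(G+\sum_{i}\sum_{j\geq1}p^{-j}H_{ij}\Big).$$
With $\alpha=\prod_{(i,j)\notin\Sigma'}H_{ij}$, we have
\begin{equation}\label{bezout}
\sum_Z\length(\cO_{J^\circ,Z}/\mathfrak a_{b\tau})\ \overline Z\cdot\alpha\leq\mathcal L^c\cdot\alpha\leq c!\,(a_1a_3n)^c\,p^{-w(\Sigma')}d.
\end{equation}
To see the first inequality, intersect successively with the divisors of $c$ general linear combinations of the generators, and discard at each step the components which contain no $Z$. A remaining component of codimension less than $c$ meets $J^\circ\setminus V_{b\tau}$, so the next intersection is proper. Discarding components can only lower intersection numbers with nef classes. The $c$ combinations form a regular sequence in $\cO_{J^\circ,Z}$, so the final multiplicity of $\overline Z$ is at least the length in (\ref{bezout}). The second inequality follows by expanding $\mathcal L^c$, since $H_{ij}^2=0$ for $j\geq1$.

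By the choice of $\Sigma'$ and the projection formula, $\overline Z\cdot\alpha\geq\delta(Z)$. So (\ref{length}) and (\ref{bezout}) give
$$\sum_Zp^{\,w(\Sigma')-w(\Sigma)}\,\delta(Z)\leq N_1d.$$
By lemma \ref{levels}, a component $Z$ dominating $X$ would contribute at least $pd>N_1d$. So there is none, and each $Z$ contributes at least the degree of its curve $C$. There are at most $r2^r$ choices for $(b,\Sigma')$.
\end{proof}

We now return to characteristic zero.

\begin{proof}[Proof of theorem \ref{log}]
Choose $k$ with $(a_2+2a_1)/h\leq\varepsilon$. Then $k$, $a_3$, $N_1$ and $N_2=r2^rN_1$ depend only on $\Lambda$ and $\varepsilon$. Call a curve exceptional if it is not contained in $G$ and is the image of a map $f$ satisfying (\ref{bad}).

Take finitely many exceptional curves, with one such map for each. Reduce as in \ref{red} modulo a prime $p$ larger than $N_1$, than the genera and than the numbers $\deg f^*D$. Then choose $n$ and $Q$ by proposition \ref{exist}. Theorems \ref{vanish} and \ref{zero} show that our curves have total $H$-degree at most $N_2d$. Each has positive degree, since $G\geq R$. So the exceptional curves are finite in number, of total degree at most $N_2d$.

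Vanishing on all of them imposes at most $(a+1)N_2d$ conditions on a section of $aH$. By lemma \ref{num} they lie in a divisor $Y'\in|aH|$ with $a=a_1+8N_2$. Put $Y=Y'+G$.

Let $C\not\subset Y$. Then (\ref{bad}) fails for every finite cover of $\tilde C$. If $g\geq1$, take \'etale covers of degree $b$, which have genus $b(g-1)+1$. If $g=0$, take cyclic covers of degree $b$ totally ramified at two points, chosen over $D$ as far as possible. They have genus $0$ and $i(f)\leq b\,(i(C,D)-2)_++2$. Dividing by $b$ and letting $b\to\infty$, we get the required inequality with $4k+2$ in place of $N_0$. We take $N_0=a+a_1+4k+2$ and add $(4k+2)\Gamma$ to $Y$.
\end{proof}

\section{Applications to hyperbolicity}

\subsection{A polarization of controlled size}
Let $(X/\Delta)$ be a smooth projective orbifold surface of general type. Put $L=K_X+\Delta$ and $v=\vol(L)$. For integral divisors we write $A\preceq A'$ if $|A'-A|\neq\emptyset$. The constants in $O(\cdot)$ are now absolute. We recall two results.

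\begin{theorem}[Hacon-McKernan-Xu, a case of {\cite[Theorem 1.3]{HMX}}]
There is an absolute constant $n_0$ such that $|\lfloor n_0L\rfloor|$ defines a birational map.
\end{theorem}

\begin{theorem}[Reider \cite{Re}]
Let $A$ be a nef divisor with $A^2\geq5$ on a smooth projective surface $Z$. If $|K_Z+A|$ has a base point, there is an effective divisor $E$ with $(A\cdot E,E^2)=(0,-1)$ or $(1,0)$.
\end{theorem}

Let $H_0$ be the moving part of $|\lfloor n_0L\rfloor|$. Its base points are resolved by a sequence $\sigma:X_1\to X$ of at most $H_0^2\leq n_0^2v$ blow-ups. Let $H_1$ be the free part on $X_1$ and $D_1=\sigma^{-1}(D)$, with its reduced structure. The ramification divisor of a projection to $\bP^2$ shows that $K_{X_1}+3H_1\succeq0$. So we have
\begin{equation}\label{eff}
K_X+3H_0\succeq0,\qquad H_0\preceq\lfloor n_0L\rfloor,\qquad2K_X+D\preceq\lfloor2L\rfloor.
\end{equation}

\begin{lemma}\label{model}
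There are a birational morphism $\psi:X_1\to Z$ onto a smooth surface and a big base point free divisor $H$ on $Z$ such that, with $D_Z=\psi_*D_1$, $d=H^2$ and $n_1=25n_0+8$,
\begin{enumerate}
\item $K_Z\preceq H$, $D_Z\preceq H$, $v\leq d$ and $K_Z^2\geq-8d$;
\item $\sigma_*\psi^*H\preceq\lfloor n_1L\rfloor$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D^+$ be the sum of the components of $D_1$ of positive $H_1$-degree. Contract successively $(-1)$-curves $E$ with $H_1\cdot E=0$ and $D^+\cdot E\leq1$, until none is left. This defines $\psi$. We keep the names $H_1$ and $D^+$ on $Z$, where $H_1$ is still big and base point free. Put
$$R_1=K_Z+3H_1,\qquad A=K_Z+D^++4H_1.$$
We have $R_1\succeq D_Z-D^+\geq0$, since a ramification divisor contains the contracted curves.

We claim that $A\cdot C\geq0$ for every irreducible curve $C$, with equality only if $K_Z\cdot C=0$. If $H_1\cdot C=0$, then either $K_Z\cdot C\geq0$, or $C$ is a $(-1)$-curve with $D^+\cdot C\geq2$, and the claim follows. If $C\subset D^+$, then $A\cdot C\geq-2+4$. In the remaining case $R_1\cdot C\geq0$, for otherwise $C$ would be a $(-1)$-curve and $R_1\cdot C\geq2$. So $A\cdot C>0$.

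Thus $A$ is nef and big, and an effective divisor $E$ with $A\cdot E=0$ has even self-intersection. By Reider's theorem,
$$H=K_Z+4A=5R_1+4D^++H_1$$
is base point free. The second expression shows that $K_Z$, $D_Z$, $K_Z+D_Z$ and $A$ are all $\preceq H$. Hence
$$v\leq\vol(K_{X_1}+D_1)\leq\vol(K_Z+D_Z)\leq d,$$
and $K_Z^2=(H-4A)^2\geq-8A\cdot H\geq-8d$.

By the choice of the contracted curves, $\psi^*(K_Z+D^+)\preceq K_{X_1}+D_1$. So (\ref{eff}) gives
$$\sigma_*\psi^*H\preceq5K_X+4D+16H_0\preceq8K_X+4D+25H_0\preceq\lfloor n_1L\rfloor.\qedhere$$
\end{proof}

We also write $H$ for its pull-backs. Since $p_g\leq h^0(H)\leq d+2$, Noether's formula shows that every smooth projective model $X'$ of $X$ satisfies
\begin{equation}\label{rho}
\rho(X')\leq10+12p_g-K_{X'}^2\leq46d-K_{X'}^2.
\end{equation}

\begin{proposition}\label{bounded}
There are birational morphisms of smooth projective surfaces $\alpha:V\to X$, $\beta:V\to X_2$ and $X_2\to Z$, compatible with $\sigma$ and $\psi$, and a reduced simple normal crossing divisor $D_2$ on $X_2$, such that
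\begin{enumerate}
\item $\beta$ is a sequence of blow-ups of nodes of $D_2$ and of its successive preimages;
\item $\alpha^{-1}(D)\subset\beta^{-1}(D_2)$;
\item $(X_2,D_2,H)$ satisfies (\ref{hyp}) with $\Lambda=n_0^2+\rho(X)/v$.
\end{enumerate}
They can be chosen so that (3) holds with an absolute $\Lambda$ instead, in case (b) of theorem \ref{main}, and in case (a) if every $(-1)$-curve meets $D$.
\end{proposition}

\begin{proof}
In general we take $V=X_2=X_1$ and $D_2=D_1$. Then (3) follows from lemma \ref{model} and $\rho(X_1)\leq\rho(X)+n_0^2v$.

\emph{Case (a).} We keep the same model and show that $\rho(X)=O(d)$. The divisor $D$ is nef. So is the big divisor $K_X+D$, since a curve on which it is negative would be a $(-1)$-curve disjoint from $D$. By (\ref{eff}), $K_X+2D\preceq\lfloor(9n_0+4)L\rfloor$. Therefore
$$-K_X^2\leq2(K_X+D)\cdot D\leq(K_X+2D)^2\leq(9n_0+4)^2v,$$
and we conclude by (\ref{rho}).

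\emph{Case (b).} By (\ref{rho}), $\rho(Z)=O(d)$. So $D_Z$ has $O(d)$ components. By the Hodge index theorem,
$$(K_Z+D_Z)\cdot D_Z=(D_Z+\tfrac12K_Z)^2-\tfrac14K_Z^2\leq O(d).$$
Hence the sum $\delta$ of the delta invariants of the singularities of $D_Z$ is $O(d)$. At most $\delta$ blow-ups make its strict transform smooth. The strict transform then has intersection number at most $2\delta$ with the reduced exceptional divisor, and at most $2\delta$ further blow-ups give simple normal crossings. Let $X_2\to Z$ be the result and $D_2$ the reduced preimage of $D_Z$. Then (\ref{hyp}) holds with an absolute $\Lambda$. A curve of $X_2$ is either exceptional over $Z$ or comes from a curve of $X_1$. So
\begin{equation}\label{over}
\text{a curve of $X_2$ whose centre on $X$ lies in $D$ belongs to $D_2$.}
\end{equation}

Let $E$ be a curve of $X$ which is exceptional over $X_2$. We claim that its log discrepancy $a(E;X_2,D_2)$, a non-negative integer, is zero. Take a common resolution, with maps $\alpha'$ to $X$ and $\beta'$ to $X_2$, and write $\beta'_*\alpha'^*L=K_{X_2}+\Delta_2$. By (\ref{over}), $\Delta_2\leq D_2$. If all the $m_i$ are finite, the coefficients of $\Delta_2$ are less than $1$. As $L$ is nef, the negativity lemma shows that $\Xi=\beta'^*(K_{X_2}+\Delta_2)-\alpha'^*L$ is effective. It contains $E$ if $L\cdot E>0$. Now
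$$1\geq a(E;X,\Delta)=a(E;X_2,D_2)+\ord_E(D_2-\Delta_2)+\ord_E\Xi.$$
The centre of $E$ lies in $D_2$, since otherwise the first term on the right would be at least $2$. Under (b) one of the last two terms is then positive, which proves the claim.

Divisors of log discrepancy zero are obtained by blowing up nodes. So there is $\beta:V\to X_2$ as in (1) such that no curve of $X$ is exceptional over $V$. Then $\alpha:V\dashrightarrow X$ is a morphism, and (2) follows from (\ref{over}).
\end{proof}

\subsection{Uniform degeneracy}

\begin{proof}[Proof of theorem \ref{main}]
In case (a), we first contract successively the $(-1)$-curves disjoint from $D$. If $\gamma:X\to X'$ is this contraction, then $L=\gamma^*L'+K_{X/X'}$ and $P=\gamma^*P'$. If $Y'$ works for $X'$, then $\gamma^*Y'+NK_{X/X'}$ works for $X$. So in every case we may apply proposition \ref{bounded}, and it suffices to find $N$ in terms of $\Lambda$.

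Apply theorem \ref{log} to $(X_2,D_2,H)$ with $\varepsilon=1/(2n_1)$. We get $Y_2\in|N_0H|$. By lemma \ref{model} there is an effective divisor $F\sim\lfloor n_1L\rfloor-\alpha_*H$. Put $N=N_0n_1$ and
$$Y=\alpha_*\beta^*Y_2+N_0F+\big(\lfloor N\Delta\rfloor-N_0\lfloor n_1\Delta\rfloor\big)\in|\lfloor NL\rfloor|.$$
This divisor contains $D$, $F$, and the curves of $X$ which are exceptional over $X_2$.

Let $C\not\subset Y$ be an irreducible curve and $C_2\not\subset Y_2$ its transform on $X_2$. Then
$$0<H\cdot C_2\leq\alpha_*H\cdot C\leq n_1\,L\cdot C.$$
On $V$, with reduced preimages, we have
$$\alpha^*(K_X+D)\leq K_V+\alpha^{-1}(D)\leq K_V+\beta^{-1}(D_2)=\beta^*(K_{X_2}+D_2).$$
Each point of $\tilde C$ which lies over $D_2$ but not over $D$ contributes at least $1$ to the degree of $\beta^{-1}(D_2)-\alpha^{-1}(D)$. So
$$0\leq i(C_2,D_2)-i(C,D)\leq(K_{X_2}+D_2)\cdot C_2-(K_X+D)\cdot C,$$
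and theorem \ref{log} gives
$$(K_X+D)\cdot C\leq(2g-2+i(C,D))_++\tfrac12L\cdot C+N_0(g-1)_+.$$
Put $\kappa=\deg(K_{\tilde C}+\Delta_C)\geq2g-2$. Using (\ref{orb}) we obtain
$$0<L\cdot C\leq(N_0+2)\,\kappa_+.$$
The negative part of $L$ is supported in $Y$, so $P\cdot C\leq L\cdot C$. As $N_0+2\leq N$, this proves (2).

Let $f:\bC\to(X/\Delta)$ be a non-constant orbifold morphism. Suppose that it is Zariski dense. As in \cite{R10}, the First Main Theorem gives
$$N^1_f(r,D)\leq\sum_i\frac1{m_i}N_f(r,C_i)\leq T_f(r,D-\Delta)+O(1).$$
By theorem \ref{smt}, $T_f(r,L)\leq o(T_f(r,A))$ outside a set of finite measure. This is impossible since $L$ is big. So the Zariski closure of $f(\bC)$ is a curve $C\not\subset D$. By theorem \ref{nev}, $\deg(K_{\tilde C}+\Delta_C)\leq0$, and by (2), $C\subset Y$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor}]
By assertion (2) of theorem \ref{main}, the curves in question lie in a member of $|NK_X|$. This bounds the sum of their degrees, and hence the number of those of positive degree. The others are $(-2)$-curves. There are at most $\rho(X)\leq10+12p_g-K_X^2\leq39K_X^2$ of them, by Noether's inequality $p_g\leq\frac12K_X^2+2$.
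\end{proof}

\subsection{Examples}

\begin{example}\rm
Every smooth orbifold $(\bP^2/\Delta)$ satisfies (a). So if $\deg\Delta>3$, its entire curves lie in a plane curve of degree at most $N(\deg\Delta-3)$, with no genericity assumption. Linear growth cannot be improved. The Fermat curve $C$ of degree $e$ has $3e$ lines which meet it in a single point, and each of them carries an entire curve of $(\bP^2/(1-\frac1m)C)$, for every $m$.
\end{example}

\begin{example}\rm
The symmetric square of a hyperelliptic curve of genus $4$ is a minimal surface of general type. It has positive irregularity and contains a smooth rational curve of canonical degree $1$. An \'etale cover of degree $b$ multiplies $K^2$ by $b$ and contains $b$ such curves. So both bounds of corollary \ref{cor} are optimal up to the constant.
\end{example}

\begin{example}\rm
Take a smooth plane curve of degree $7$ and $b$ general lines. Let $X$ be the blow-up of the $7b$ points where the lines meet the curve. Let $C$ be the strict transform of the curve, $E$ the exceptional divisor and $\Delta=(1-\frac1m)C$, with $2\leq m\leq\infty$. If $H$ is the pull-back of a line, then
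$$K_X+\Delta\sim_{\mathbb Q}\Big(4-\frac7m\Big)H+\frac1mE,$$
which is big. The strict transforms of the lines are rational curves disjoint from $C$. A member of $|\lfloor N(K_X+\Delta)\rfloor|$ projects to a plane curve of degree at most $4N$, so it can contain them only if $N\geq b/4$.

Thus no absolute constant works for all orbifold surfaces of general type, and $N$ must grow at least linearly with $\rho(X)/\vol(K_X+\Delta)$. For $m=\infty$ the divisor $K_X+\Delta$ is nef, so the finiteness of the $m_i$ in (b) cannot be omitted.
\end{example}

\end{document}
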